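\documentclass[12pt]{article}
\title{How much of the $\operatorname{Sine}_\beta$ spectrum does a finite matrix contain?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cN}{\mathcal N}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\tW}{\widetilde W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sE}{\mathsf E}
\newcommand{\sH}{\mathsf H}
\newcommand{\sF}{\mathsf F}
\newcommand{\sm}{\mathsf m}
\newcommand{\ck}{\mathsf c}
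\newcommand{\hD}{\widehat D}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Sineb}{\operatorname{Sine}_{\beta}}
\newcommand{\Sineop}{\mathtt{Sine}_{\beta}}

\begin{document}
\maketitle

\begin{abstract}
The bulk limit of the $\beta$-ensembles is the spectrum of a random Dirac operator. We show that an ensemble of size $n$ can be made to coincide with this spectrum on a window of length $L=o(n)$, and we find the optimal order of the probability of failure for every $\beta>0$. It is $(L/n)^{\min(1,2/\beta)}$ for the Gaussian ensemble and $(L/n)^2$ for the circular ensemble.

In the circular case we also find the sharp constant, which does not depend on $\beta$, and the first finite size correction for every bounded local observable. This proves a conjecture of Forrester and Shen.
\end{abstract}

\section{Introduction}

\subsubsection*{The operator and the finite ensembles}

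\citet{VV17} built a self-adjoint Dirac operator $\Sineop$ from hyperbolic Brownian motion. Their main theorem states that its spectrum $\Lambda$ is the $\Sineb$ process, the bulk limit of the Gaussian $\beta$-ensemble found in \citet{VV09}. The same process is the limit of the circular $\beta$-ensemble, by \citet{KS}, \citet{Nakano} and \citet{VV17}. These are statements about weak convergence on bounded windows, and they leave open the following question.
\[
\text{\it How many eigenvalues can a matrix of size $n$ share with the operator?}
\]
For point processes $\Xi,\Xi'$ let $d_L(\Xi,\Xi')$ be the total variation distance between the laws of their restrictions to $(-L,L)$. This is the least probability, over all couplings, that they fail to have exactly the same points there. We determine its order for both ensembles.

\subsubsection*{Gaussian ensembles}

Let $\lambda_1,\dots,\lambda_n$ have density proportional to $\prod_{j<k}|\lambda_j-\lambda_k|^\beta e^{-\frac\beta4\sum\lambda_j^2}$. We unfold them with the semicircle law and center at an energy $E\in(-2,2)$:
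\[
\Phi(x)=\int_{-\infty}^x\sqrt{(4-u^2)_+}\,du,\qquad
\Gamma_n=\{n\Phi(\lambda_j/\sqrt n)\},\qquad \Lambda_n^E=\Gamma_n-n\Phi(E).
\]
The results quoted above say that $\Lambda_n^E\Rightarrow\Lambda$.

\begin{theorem}\label{thm:G}
For $\beta>0$ and $0<E_0<2$ there are $c,C,L_0>0$ such that
\[
c\,(L/n)^{\min(1,2/\beta)}\le\sup_{|E|\le E_0}d_L(\Lambda_n^E,\Lambda)\le C\,(L/n)^{\min(1,2/\beta)}.
\]
The upper bound holds for $1\le L\le n$, and the lower bound for $L_0\le L\le n$.
\end{theorem}

For $\beta=2$, \citet{CT} used the determinantal structure to get the rate $1/n$ for the number of points in a fixed set. We know of no earlier total variation rate for general $\beta$. The exponent $2/\beta$ is that of the oscillating correction to the density computed for even $\beta$ by \citet{DF}. The exponent $1$ for $\beta<2$ comes from the $1/n$ correction to the semicircle law, so it is tied to this unfolding. Theorem \ref{thm:G} is proved in Section \ref{s:G}.

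\subsubsection*{Circular ensembles}

Let $x_1,\dots,x_n$ have density proportional to $\prod_{j<k}|e^{ix_j}-e^{ix_k}|^\beta$, and set $\Lambda_n=\{nx_j\}+2\pi n\Z$. This is also the spectrum of a Dirac operator. \citet{VV20} coupled that operator with $\Sineop$ so that the squared Hilbert--Schmidt distance of the inverses is eventually at most $n^{-1}\log^6n$. In their coupling the $k$th eigenvalues differ by at most $(1+k^2)n^{-1/2+\eps}$ for $|k|\le n^{1/2-\eps}$, and by $o(1)$ for $|k|\le n^{1/4}/\log^2n$. \citet{Kwak} recently gave a coupling with squared distance of exact order $1/n$. For $\beta=2$ and the number of points in a fixed set, \citet{MM} obtained the rate $n^{-3/2}$ and \citet{Cai} the rate $n^{-2}$.

We do not improve the Hilbert--Schmidt bounds. We show that the spectra are much closer than those bounds suggest.

\begin{theorem}\label{thm:C}
For $\beta>0$ there are $c,C>0$ such that
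\[
c\,(L/n)^2\le d_L(\Lambda_n,\Lambda)\le C\,(L/n)^2,\qquad 1\le L\le n.
\]
If $L\to\infty$ and $L/n\to0$ then
\begin{equation}\label{const}
d_L(\Lambda_n,\Lambda)\sim\frac{1}{24\sqrt{2\pi e}}\Big(\frac Ln\Big)^2 .
\end{equation}
Moreover, $\Sineop$ and all the $\Lambda_n$ can be realized on one probability space so that
\begin{equation}\label{coupling}
\PP\big(\Lambda_k\cap(-L,L)=\Lambda\cap(-L,L)\text{ for all }k\ge n\big)\ge1-C(L/n)^2,\qquad n,L\ge1.
\end{equation}
\end{theorem}

Apply the Borel--Cantelli lemma to \eqref{coupling} along $n=2^j$. It shows that a.s., for all large $n$, the two operators have the same eigenvalues of absolute value less than $n/\log^{1/2+\eps}n$.

\subsubsection*{The finite size correction}

Theorem \ref{thm:C} rests on an expansion in which the correction is a second derivative under dilation.

\begin{theorem}\label{thm:exp}
Let $\beta>0$ and $n,L\ge1$. Let $F$ be a measurable function of the points in $(-L,L)$ with $|F|\le1$. Then $t\mapsto\EE F(\Lambda/t)$ is smooth for $t>0$, and
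\[
\Big|\EE F(\Lambda_n)-\EE F(\Lambda)+\frac1{6\beta n^2}\,\frac{d^2}{dt^2}\EE F(\Lambda/t)\Big|_{t=1}\Big|\le C_\beta(L/n)^4.
\]
\end{theorem}

Let $\mathcal E_n(s;\xi)=\EE(1-\xi)^{\#\Lambda_n\cap(0,2\pi s)}$. Then $\mathcal P_n=\xi^{-2}\partial_s^2\mathcal E_n$ is the generating function of the spacing densities at unit intensity, and $\mathcal P_n(s;0)$ is understood as the two-point function. Define $\mathcal E,\mathcal P$ in the same way from $\Lambda$.

\begin{corollary}\label{cor:FS}
For $\beta>0$ and $|1-\xi|\le1$, locally uniformly in $s>0$,
\[
\mathcal P_n(s;\xi)=\mathcal P(s;\xi)-\frac1{6\beta n^2}\,\partial_s^2\big(s^2\mathcal P(s;\xi)\big)+O(n^{-4}).
\]
\end{corollary}

\citet{FS} proved this form of the correction for $\beta=1,2,4$, and for $\xi=0$ when $\beta$ is even. They conjectured it for all $\beta>0$, see their (4.16) and (4.22). The circular results are proved in Section \ref{s:C}.

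\subsubsection*{Adding one eigenvalue}

We compare sizes $n$ and $n+1$. In Section \ref{s:path} the two spectra are joined by moving the first coefficient of the matrix model, and an exact identity describes how expectations change along this path. Section \ref{s:ibp} bounds the resulting terms without using any smoothness of the observable. The tool is integration by parts in the eigenvalues and the spectral weights together. In the circular case the increments are summable. In the Gaussian case they give a heat equation in the position of the window, whose decay rate is $2/\beta$.

Rank one perturbations of these matrix models are well known, see \citet{FR} and \citet{BV}. Our identities can be viewed as finite versions of the scaling identity for the $\Sineb$ phase used by \citet{LQVV}. The integration by parts extends the loop equations of \citet{Joh}, and Lemma \ref{lem:local} follows the method of \citet{BMP}.

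\section{Quick review of log-gases}\label{s:review}

Throughout, $a=\beta/2$, $N=n+1$ and $p=an+1$. We write $\nu(g)=\int g\,d\nu$, $\cN=\sum\delta_{x_j}$, and $\|\cdot\|_q$ for the $L^q$ norm of a random variable. Constants may depend on $\beta$, on $E_0$, and on the orders of the moments and derivatives involved. The size $n$ is assumed large in terms of these. We fix $\varrho\in C_c^\infty(-1,1)$ with $0\le\varrho\le1$ and $\varrho=1$ on $[-\frac12,\frac12]$.

\subsection{Test functions and the loop equation}

A \emph{test function} on an interval $I$ is a function $F=\mathcal F(\cN(g_1),\dots,\cN(g_k))$, where $g_i\in C_c^\infty(I)$ and $\mathcal F$ is smooth, with all derivatives of polynomial growth. Every measurable function of the points in $I$ that is bounded by $1$ is reached from test functions bounded by $1$ through iterated pointwise limits. So test functions suffice for computing $d_L$. They are preserved by
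\[
D_\phi=\sum_j\phi(x_j)\partial_{x_j},\qquad \hD_\phi=n^{-1}D_\phi .
\]
We write $\partial$ and $D$ for $D_\phi$ with $\phi(x)=1$ and $\phi(x)=x$, respectively.

We treat the circle $\R/2\pi\Z$ and the line together, with the following notation.
\[
\begin{array}{llll}
\text{circle:}&\ck(x)=\cot(x/2),&U=0,&dm=dx/2\pi,\\
\text{line:}&\ck(x)=2/x,&U(x)=x^2/2,&dm=d\Phi/2\pi.
\end{array}
\]
The \emph{log-gas} with $n$ or $N$ particles has density proportional to $\Delta^{2a}e^{-an\sum U(x_j)}$, where $\Delta$ is the absolute Vandermonde determinant of the $e^{ix_j}$, or of the $x_j$. On the line this is the Gaussian ensemble, of either size, divided by $\sqrt n$. Set
\[
Q_\phi(\nu,\nu')=\frac12\iint(\phi(x)-\phi(x'))\,\ck(x-x')\,d\nu(x)\,d\nu'(x'),
\]
with the integrand extended continuously to the diagonal. Then $Q_\phi(m,m)=m(\phi U')$, and integration by parts gives the loop equation
\begin{equation}\label{loop}
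\EE D_\phi G=-\EE\big[G\,\big(aQ_\phi(\cN,\cN)-an\,\cN(\phi U')+(1-a)\cN(\phi')\big)\big].
\end{equation}
For nonreal $\omega$ let $C_\omega(x)=\ck(x-\omega)$. The kernel of $Q_{C_\omega}$ is $-\frac12C_\omega(x)C_\omega(x')$ on the line, and the same minus $\frac12$ on the circle. On the line $m(C_\omega)=2m_0$, where $m_0^2+\omega m_0+1=0$.

We work in an interval $J=(E-2\delta,E+2\delta)$ with $1/n\le\delta\le1$. On the circle $E=0$, and on the line $J$ stays in a fixed compact subset of $(-2,2)$. Put
\[
|\phi|_M=\max_{j\le M}\,\delta^j\sup_J|\phi^{(j)}|.
\]
We recall the Helffer--Sj\"ostrand representation. For $\phi\in C_c^\infty(J)$ let $\tilde\phi(x+iy)=\varrho(y/\delta)\sum_{j\le M}\phi^{(j)}(x)(iy)^j/j!$ and $d\mu_\phi=(2\pi)^{-1}\bar\partial\tilde\phi\,dx\,dy$. This measure annihilates entire functions, and the Cauchy--Pompeiu formula gives
\begin{equation}\label{HS}
\phi=\int C_\omega\,d\mu_\phi,\qquad
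Q_\phi(\nu,\nu')=-\frac12\int\nu(C_\omega)\nu'(C_\omega)\,d\mu_\phi,\qquad
\int\frac{\delta^M d|\mu_\phi|}{|\Im\omega|^M}\le C\delta|\phi|_{M+1}.
\end{equation}
The order $M$ is taken as large as each use requires.

\subsection{Known results}

The process $\Lambda$ is simple and stationary with intensity $1/2\pi$. It has arbitrarily many points in any given interval with positive probability \citep{HV}.

Let $x_1,\dots,x_N$ be the log-gas, and let $u_1,\dots,u_N$ be independent of it with the Dirichlet$(a,\dots,a)$ law. For smooth $G$, integration by parts gives
\begin{equation}\label{dirichlet}
\EE[(aNu_j-a)G]=\EE\big[u_j\big(\partial_{u_j}-\textstyle\sum_ku_k\partial_{u_k}\big)G\big].
\end{equation}

On the circle, define the Schur function $f$ by
\[
\frac{1+zf(z)}{1-zf(z)}=\sum_j u_j\frac{e^{ix_j}+z}{e^{ix_j}-z},
\qquad\text{and let}\qquad M_\eps(z)=\frac{z+\eps}{1+\bar\eps z}.
\]
By \citet{KN} the Schur parameters of $f$ are independent and rotationally invariant. Thus $f=M_\alpha(zf_1)$, where $\alpha=f(0)$ has density proportional to $(1-|\alpha|^2)^{p-2}$ on the disk, and $f_1$ is an independent Schur function for $n$ particles. The laws of $f$ and $f_1$ are invariant under multiplication by unimodular constants. Since $(1-|\alpha|^2)^{-2}d^2\alpha$ is M\"obius invariant, it follows that
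\begin{equation}\label{mobius}
\EE\,G(M_\eps\circ f)=\EE\Big[\frac{(1-|\eps|^2)^p}{|1-\bar\eps\alpha|^{2p}}\,G(f)\Big],\qquad
\frac{1+f}{1-f}\stackrel d=Y_0\frac{1+zf_1}{1-zf_1}+iX_0,
\end{equation}
where $Y_0+iX_0=(1+\alpha)/(1-\alpha)$.

On the line, \citet{DE} show that $\sum u_j\delta_{x_j}$ is the spectral measure of a Jacobi matrix with independent entries. Expanding in its first row gives
\begin{equation}\label{jacobi}
\sum_{j=1}^N\frac{u_j}{x_j-\omega}=\frac{-1}{\omega+\sm(\omega)},\qquad \sm(\omega)=-g_0+\sum_{j=1}^n\frac{g_j}{x'_j-\omega}.
\end{equation}
Here $x'$ is the $n$-particle gas, $g_0$ is centered normal with variance $1/(an)$, each $an\,g_j$ with $j\ge1$ is Gamma$(a)$, and all of these are independent.

Two central limit theorems are used, only for the lower bounds and for \eqref{const}. On the line, let $g$ be smooth with $g'$ compactly supported, and write $g(2\cos\vartheta)=\sum_{k\ge0}c_k\cos k\vartheta$. By \citet{Joh}, for the $n$-particle gas $\cN(g)-nm(g)$ converges in law, together with its mean, to a normal variable with
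\begin{equation}\label{clt}
\text{mean }\ \Big(\frac2\beta-1\Big)\Big(\frac{g(2)+g(-2)}4-\frac{c_0}2\Big),\qquad\text{variance }\ \frac1{2\beta}\sum_kkc_k^2 .
\end{equation}
On the circle, let $g\in C_c^\infty(\R)$, $\delta\to0$ and $n\delta/\log^3n\to\infty$. By Theorem 1.1 of \citet{Lambert}, the centered statistic $\cN(g(\cdot/\delta))$ is asymptotically normal with variance $[g]^2/a$, where $[g]^2=\frac1{4\pi^2}\int|k|\,|\int g(x)e^{-ikx}dx|^2dk$.

\subsection{A local law}

\begin{lemma}\label{lem:local}
Consider the $n$-particle gas, and let $\Re\omega\in J$ and $0<y=|\Im\omega|\le1$. Let the weights $g_1,\dots,g_n$ be independent of the gas, and either as in \eqref{jacobi} or Dirichlet$(a,\dots,a)$. Then
\[
\|\cN(C_\omega)-nm(C_\omega)\|_q\le\frac Cy,\qquad
\Big\|\sum_jg_jC_\omega(x_j)-m(C_\omega)\Big\|_q\le\frac C{\sqrt{ny}}+\frac C{ny}.
\]
\end{lemma}

\begin{proof}
Assume $\Im\omega>0$ and let $S=\cN(C_\omega)$, so that $\Im S>0$. For $\phi=C_\omega$ the first two terms in \eqref{loop} add up to $-\frac a2T$, where $T=(S-S_+)(S-S_-)$. Here $S_+=nm(C_\omega)$, while $S_-=-in$ on the circle and $S_-=2n/m_0$ on the line. Since $|S_\pm|\le Cn$ and $\Im S_-\le-cn$, we have $|T|\ge c|S-S_+|(|S|+n)$.

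The bounds $|C_\omega|\le C/y$ and $|C_\omega'|\le\Im C_\omega/y$ give $|\cN(\phi')|\le|S|/y$ and $|D_\phi T|+|D_\phi\bar T|\le C(|S|+n)^2/y^2$. Put $e=\|S-S_+\|_{2q}$ and $b=(e+n)/y$. Take $G=T^{q-1}\bar T^q$ in \eqref{loop}. H\"older's inequality yields $\|T\|_{2q}^2\le C(b\|T\|_{2q}+b^2)$. Hence $e(e+n)\le C\|T\|_{2q}\le Cb$, which is the first claim.

For independent weights, the Marcinkiewicz--Zygmund inequality bounds the $L^q$ norm of $\sum(g_j-\frac1n)C_\omega(x_j)$ by that of $\frac Cn(\sum|C_\omega(x_j)|^2)^{1/2}\le\frac Cn(n+2|S|/y)^{1/2}$. The second claim follows. The Dirichlet weights $u_j=g_j/\sum g_k$ satisfy $\EE[g_j|u]=u_j$, so Jensen's inequality covers them too.
\end{proof}

With $y=1/n$ the lemma bounds all moments of the number of points of $\Lambda_n$ or $\Lambda_n^E$ in a fixed interval. So the expectations of test functions converge to their values for $\Lambda$.

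\section{Adding one eigenvalue}\label{s:path}

In this section we join the ensembles of sizes $n$ and $N$ by a path. Each configuration on the path is the set of poles of a function $h$, and we first describe how such functions move.

\subsection{Riccati fields}

Let $h$ be real and smooth on $J$, apart from finitely many simple poles $x_j$ near which $h(x)=2v_j/(x-x_j)+r_j+o(1)$. A test function $F$ on $J$ is a functional of $h$ through the poles. For smooth $\phi_0,\phi_1,\phi_2$, the equation
\[
\dot h=\tfrac12\phi_2h^2+\phi_1h+\phi_0
\]
moves each value $h(x)$ by a M\"obius map. We call the derivative of functionals along this flow a \emph{Riccati field}, and denote it by $\sE_{\phi_2}+\sH_{\phi_1}+\sF_{\phi_0}$. Complex coefficients are allowed by linearity. Direct computation gives
\begin{gather}
\sE_\phi x_j=\phi(x_j)v_j,\qquad \sE_\phi v_j=\phi'(x_j)v_j^2+\phi(x_j)v_jr_j,\label{poles}\\
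[\sF_\chi,\sE_\phi]=\sH_{\chi\phi},\qquad[\sH_\chi,\sE_\phi]=\sE_{\chi\phi},\qquad \sH_\chi F=\sF_\chi F=0.\label{comm}
\end{gather}

For $g\in C_c^\infty(J)$ let $I_k(g)=\sum_j\operatorname{Res}_{x_j}(gh^k)$, the residues being read off from Taylor expansions. A Riccati field maps $\cN(g)$ to $\frac12I_1(\phi_2g')$, and $I_k(g)$ to $k(\frac12I_{k+1}(\phi_2g)+I_k(\phi_1g)+I_{k-1}(\phi_0g))$. So a product of Riccati fields applied to $F$ is a polynomial in such sums, with test functions as coefficients. If $h$ is meromorphic with real poles, then Stokes' theorem gives
\begin{equation}\label{Ik}
I_k(g)=-2\int h(\omega)^k\,d\mu_g(\omega).
\end{equation}
In particular these polynomials stay smooth when poles collide.

On both paths below we will have
\begin{equation}\label{h}
h(x)=\sum_jv_j\,\ck(x-x_j)-U'(x)+c_0,\qquad v_j=u_j/P(x_j),\qquad V:=\sum_jv_j\delta_{x_j}.
\end{equation}
Here $P$ is deterministic and $c_0$ is a random constant. The pair $(x,u)$ has an explicit density, the \emph{tilt}, with respect to the $N$-particle gas with independent Dirichlet weights.

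\subsection{The circular path}

For $s\in[0,1]$ put $r=(1-s)/(1+s)$, $z=e^{ix}$ and $\sigma=\tan(x/2)$. Then $M_r(z)=e^{i\tau}$ with $\tau=\tau_s(x)=2\arctan(s\sigma)$. Define
\[
B=M_r(z)f(z),\qquad h=-i\,\frac{1+B}{1-B},\qquad P=\tau'=\frac{1-r^2}{|1+rz|^2},\qquad \kappa=\frac1{1+rz},
\]
and note that $2\Re\kappa=1+P$. Let $\Xi_s=\{x:B=1\}$ be the set of poles of $h$. The weights are $v_j=1/(|f'|+P)$, evaluated at $x_j$.

At $s=1$ we get the ensemble of size $N$, with $v=u$ and $c_0=0$. At $s=0$ we have $B=f$. By \eqref{mobius} this is the ensemble of size $n$, where $v$ is $Y_0$ times a Dirichlet vector and $c_0=X_0$.

For $s>0$ the equation $B=1$ is equivalent to $z\tilde f=1$, where $\tilde f=M_{-r}\circ f$. The weights of the measure with Schur function $\tilde f$ are $u_j=1/(1+|\tilde f'|)=P(x_j)v_j$. We have $\sum u_je^{-ix_j}=\tilde f(0)=M_{-r}(\alpha)$, and so $(1-r^2)V(\kappa)=1+r\tilde f(0)$. Now \eqref{mobius}, and the value of $h$ at $z=0$, give
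\begin{equation}\label{tiltC}
V(\kappa)=\frac1{1-r\alpha},\qquad\text{tilt}\ \propto\ |V(\kappa)|^{-2p},\qquad c_0=2\Im V(\kappa).
\end{equation}

Multiplication of $B$ by $e^{-i\eps\phi}$ is generated by the Riccati field $\cX_\phi=\sE_\phi+\frac12\sF_\phi$. The Schwarz lemma gives $|h(\omega)|\le C/((1-|\alpha|)|\Im\omega|)$ for $|\Im\omega|\le1$. Together with \eqref{Ik}, this justifies the differentiations under the expectation below, as well as continuity at $s=0$.

\begin{proposition}\label{prop:idC}
For $s\in(0,1]$, real smooth $\phi$ and a test function $F$ on $J$,
\[
a\,\EE\big[D_\phi F-\cX_{(n+P)\phi}F\big]=2r\,\Im\,\EE\big[\cX_{1-e^{-i\tau}}\cX_{\kappa\phi}F\big]
\]
whenever $F$ is real.
\end{proposition}

\begin{proof}
Apply \eqref{dirichlet} with $G$ equal to the tilt, which is homogeneous of degree $-2p$ in $u$. With all functions evaluated at $x_j$,
\[
a=\EE\big[v_j\big((aN-2p)P+2p\Re(\kappa(1-r\alpha))\big)\,\big|\,x\big]
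=\EE\big[v_j\big(a(n+P)+2r\Re(\kappa z-p\kappa\alpha)\big)\,\big|\,x\big],
\]
where we used $1-P=2r\Re(\kappa z)$. So the left side of the claim is $2r\Re\,\EE[\cX_{z\kappa\phi}F-p\alpha\cX_{\kappa\phi}F]$.

Differentiate the first identity in \eqref{mobius} with respect to $\bar\eps$ at $0$. The variation $\dot f=-f^2$ corresponds to $\dot h=-\frac i2e^{-i\tau}(h+i)^2$, which is the field $-i\cX_{e^{-i\tau}}+\sH_{e^{-i\tau}}+i\sF_{e^{-i\tau}}$. Rotational invariance of $f$ gives $\EE\,\cX_1\cX_{\kappa\phi}F=0$. Using \eqref{comm} we obtain
\[
\EE[p\alpha\,\cX_{\kappa\phi}F]=\EE\big[i\cX_{1-e^{-i\tau}}\cX_{\kappa\phi}F+\cX_{e^{-i\tau}\kappa\phi}F\big].
\]
Since $e^{-i\tau}\kappa=\overline{z\kappa}$, the first order terms cancel in the real part.
\end{proof}

\subsection{The Gaussian path}

Add $t\in\R$ to the first diagonal entry $g_0$ of the Jacobi matrix. The new spectrum $\Xi_t$ and its weights are given by
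\[
\sum_j\frac{u_j}{x_j-\omega}=G_t(\omega):=\frac1{t-\omega-\sm(\omega)}.
\]
So $\Xi_0$ is the $N$-particle gas, and as $t\to\pm\infty$ the points in $J$ converge to those of $x'$. Put
\[
R=R_t(x)=1-tx+t^2,\qquad P=1/R,\qquad c_0=0,\qquad \la t\ra=1+|t|.
\]
On $J$ we have $R\asymp\la t\ra^2$. Weights $v_j=R(x_j)u_j$ outside $[-2,2]$ may be negative, which does no harm. Since $\sum u_jx_j=t+g_0$,
\begin{equation}\label{tiltG}
V(1)=1-tg_0,\qquad\text{tilt}\ \propto\ e^{ant\sum u_jx_j}\ \propto\ e^{-anV(1)},\qquad h=2t-x-2RG_t.
\end{equation}

Let $\cY_\phi$ generate the addition of $\eps\phi$ to $1/G_t$. On functionals of $G_t$ we have $\partial_t=\cY_1$. At a fixed $t$, $\cY_\phi$ is the Riccati field
\begin{equation}\label{Y}
\dot h=\frac\phi{2R}\,(h+x-2t)^2,\qquad\text{and}\qquad \cY_\phi F=\sE_{\phi/R}F .
\end{equation}
Its coefficients are bounded uniformly in $t$. Differentiation under the expectation is justified by \eqref{Ik} and $|G_t(\omega)|\le1/|\Im\omega|$.

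\begin{proposition}\label{prop:idG}
For $t\in\R$, smooth $\phi$ and a test function $F$ on $J$,
\[
\EE\,\cY_\phi F=\EE\,\hD_{\phi/R}F-\frac1n\,\EE\big[\cY_{\phi/R}F+\cY_1\cY_{t\phi/(aR)}F\big].
\]
\end{proposition}

\begin{proof}
Formula \eqref{dirichlet} applied to the tilt gives $1=\EE[u_j(nR(x_j)+1+ntg_0)\,|\,x]$. Multiply by $(\phi/nR)(x_j)\partial_{x_j}F$ and sum over $j$. The function $G_t$ depends on $g_0$ only through $g_0+t$, so Gaussian integration by parts replaces the factor $g_0$ by $\cY_1/(an)$.
\end{proof}

\section{Integration by parts}\label{s:ibp}

The goal of this section is the following estimate. Its point is that no derivative of $F$ appears on the right. For a Riccati field $\mathcal V$, let $|\mathcal V|_M$ be the largest norm of its three coefficients.

\begin{proposition}\label{prop:key}
For $k,l\ge0$ there are $C,M$ with the following property, uniformly in $\delta$ and along both paths ($0<s\le1$, $t\in\R$). For Riccati fields $\mathcal V_i$, smooth functions $\chi_i$ and a test function $F$ on $(E-\delta,E+\delta)$,
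\[
\big|\EE\,\mathcal V_1\cdots\mathcal V_k\,\hD_{\chi_1}\cdots\hD_{\chi_l}F\big|\le C\,\|F\|_2\prod_i|\mathcal V_i|_M\prod_i|\chi_i|_M .
\]
\end{proposition}

\subsection{Moments along the paths}

Write $\tN=\cN-nm$ and $\eta=\sqrt{\delta/n}$, so that $1/n\le\eta\le\min(\delta,n^{-1/2})$.

\begin{lemma}\label{lem:mom}
On both paths, for $\Re\omega\in J$ and $0<y=|\Im\omega|\le\delta$,
\[
\|\tN(C_\omega)\|_q\le C/y,\qquad \|V(C_\omega)-m(C_\omega)\|_q\le C(\eta/\delta)(\delta/y)^3.
\]
\end{lemma}

\begin{proof}
Assume $\Im\omega>0$. In any interval, the number of points differs by at most $3$ from the number for the $n$-particle end of the path. On the line this is interlacing, and on the circle it holds because $\tau$ increases by at most $2\pi$ in one period. Since $\sup|C_\omega|+\int|C_\omega'|\le C/y$, the first bound follows from Lemma \ref{lem:local}.

On the circle, $V(C_\omega)-m(C_\omega)=c_0+2iB/(1-B)$ at $z=e^{i\omega}$. The variables $c_0$, $X_0$ and $Y_0-1$ are $O(n^{-1/2})$ in $L^q$. The law of $f(z)$ is rotationally invariant and $|M_r(z)|\le1$. Circular means of the subharmonic function $|w/(1-w)|^q$ increase with the radius, so $\|B/(1-B)\|_q\le\|f/(1-f)\|_q$. Now use \eqref{mobius} and Lemma \ref{lem:local}.

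On the line,
\[
\tfrac12\big(V(C_\omega)-m(C_\omega)\big)=(\sm-m_0)\frac{t+m_0}{t-\omega-\sm},\qquad
\Big|\frac{t+m_0}{t-\omega-\sm}\Big|\le1+\frac{|m_0+\omega+\sm|}{\Im(\omega+\sm)}.
\]
Lemma \ref{lem:local} bounds $\sm-m_0$, so it remains to show $\|1/\Im(\omega+\sm)\|_q\le C(1+1/(ny))$. Choose $c\le1$ so that $\Im m_0\ge2c$ up to height $1$ above $J$, and let $y'=K\max(y,1/n)$ with $K\ge1$. The ratio $\Im(\omega+\sm)/y$ is at least $1$ and decreases in $y$. If it is less than $c/y'$, then $y'<1$ and $\Im\sm(\Re\omega+iy')<c$. By Lemma \ref{lem:local} this has probability $O(K^{-q'})$ for every $q'$.
\end{proof}

\subsection{Vector fields on eigenvalues and weights}

To remove the constraint $\sum u_j=1$, take an independent $\lambda$ such that $aN\lambda$ is Gamma$(aN)$. Set $w_j=\lambda v_j$, $W=\lambda V$ and $\tW=W-m$. Then $\lambda=W(P)$, and $(x,w)$ has density proportional to
\begin{equation}\label{density}
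\Delta^{2a}e^{-an\sum U(x_j)}\prod_j|P(x_j)|^a|w_j|^{a-1}\cdot e^{\Psi},\qquad
\Psi=-aN\lambda-\begin{cases}2p\log|W(\kappa)/\lambda|&\text{(circle)},\\ anW(1)/\lambda&\text{(line)}.\end{cases}
\end{equation}
For $\phi\in C_c^\infty(J)$ let $\hD_\phi$ act at fixed $w$, and define a vector field $X_\phi$, modeled on \eqref{poles}, by
\[
X_\phi x_j=\phi(x_j)w_j,\qquad
X_\phi w_j=\phi'(x_j)w_j^2+\phi(x_j)w_j\Big(\sum_{k\ne j}w_k\ck(x_j-x_k)-U'(x_j)\Big).
\]
Both fields move only particles in $J$, where $P$ and $w_j$ are positive. For smooth $g$,
\begin{equation}\label{action}
\begin{aligned}
X_\phi\cN(g)&=W(\phi g'),&\qquad X_\phi W(g)&=Q_{\phi g}(W,W)-W(\phi gU'),\\
\hD_\phi\cN(g)&=\cN(\phi g')/n,& \hD_\phi W(g)&=W(\phi g')/n .
\end{aligned}
\end{equation}
Each such field $Z$ satisfies $\EE ZG=-\EE[S_ZG]$, where $S_Z$ is its divergence with respect to \eqref{density}:
\begin{align*}
S_{X_\phi}&=2aQ_\phi(\cN,W)-anW(\phi U')-a\cN(\phi U')+(2-a)W(\phi')+aW(\phi P'/P)+X_\phi\Psi,\\
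S_{\hD_\phi}&=\tfrac anQ_\phi(\cN,\cN)-a\cN(\phi U')+\tfrac{1-a}n\cN(\phi')+\tfrac an\cN(\phi P'/P)+\hD_\phi\Psi .
\end{align*}
In the first formula, the singular terms from $\Delta$ and from the weights combine to $a\sum_{j\ne k}w_k(\phi(x_j)-\phi(x_k))\ck(x_j-x_k)=2aQ_\phi(\cN,W)-2aW(\phi')$.

We only use functions $G$ that are smooth, with polynomial growth in $x$, $w$ and $1/\lambda$. For these there are no boundary terms, because $\Delta^{2a}$ is absolutely continuous, $X_\phi w_j$ vanishes at $w_j=0$, and the density decays exponentially.

For a function $\zeta$ of $(x,w)$ we write $\zeta=\cO(\eps)$ if for all $k\ge0$ and $q\ge1$ there are $C,M$ such that
\begin{equation}\label{O}
\|Z_1\cdots Z_k\zeta\|_q\le C\eps\prod_i|\phi_i|_M\qquad\text{whenever }Z_i\in\{X_{\phi_i},\hD_{\phi_i}\}.
\end{equation}
If $\zeta$ depends on $\omega$ as in Lemma \ref{lem:mom}, we allow a further factor $(\delta/|\Im\omega|)^M$. If it depends linearly on a function $\phi$, we allow a factor $|\phi|_M$. By the Leibniz rule and H\"older's inequality such bounds can be multiplied.

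\begin{lemma}\label{lem:O}
We have $\tN(C_\omega)=\cO(1/\delta)$ and $\tW(C_\omega)=\cO(\eta/\delta)$. The variables $\lambda^{\pm1}-1$, $W(\kappa)^{\pm1}-1$ (circle) and $(W(1)-1)/\la t\ra$ (line) are $\cO(n^{-1/2})$. Moreover $S_{X_\phi}$ and $S_{\hD_\phi}$ are $\cO(1)$.
\end{lemma}

\begin{proof}
We prove the first two sentences by induction on the number $k$ of fields in \eqref{O}. For $k=0$ they follow from Lemma \ref{lem:mom}, \eqref{tiltC} and \eqref{tiltG}. Suppose that they hold for up to $k$ fields. By \eqref{HS}, so do the bounds
\begin{equation}\label{sizes}
\begin{gathered}
\tN(\phi),\ Q_\phi(\tN,m),\ Q_\phi(\tN,W)=\cO(1),\qquad \tW(\phi),\ Q_\phi(\tW,m)=\cO(\eta),\\
Q_\phi(\tW,\tW)=\cO(1/n),\qquad Q_\phi(\tN,\tN)=\cO(1/\delta),\qquad W(\phi),\ \cN(\phi)/n=\cO(\delta).
\end{gathered}
\end{equation}
Since $Q_\phi(m,m)=m(\phi U')$, we get $Q_\phi(W,W)-W(\phi U')=\cO(\eta)$. Also $|g'|_M\le|g|_{M+1}/\delta$. So \eqref{action} shows that, for up to $k$ further fields,
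\begin{equation}\label{Zsize}
Z\cN(g)=\cO(1),\qquad ZW(g)=\cO(\eta).
\end{equation}
Apply this to $g=C_\omega$, for which $|g|_M\le C\delta^{-1}(\delta/|\Im\omega|)^{M+1}$, and to $g=1,P,\kappa$, which have bounded norms. For the inverses use $Z\zeta^{-1}=-\zeta^{-2}Z\zeta$. This completes the induction.

On the circle and on the line, respectively,
\begin{align*}
Z\Psi&=-p\,ZW(1)+\big(1-a+2p(\lambda^{-1}-1)\big)ZW(P)-2p\Re\big[(W(\kappa)^{-1}-1)ZW(\kappa)\big],\\
Z\Psi&=-an\lambda^{-1}ZW(1)+a\big(nW(1)\lambda^{-2}-N\big)ZW(P),
\end{align*}
for a real field $Z$. On the line $|P|_M\le C\la t\ra^{-2}$. So in both cases \eqref{Zsize} gives $Z\Psi=-an\,ZW(1)+\cO(1)$. Substituting this and \eqref{action}, we find that the large terms cancel:
\begin{align*}
S_{X_\phi}&=2aQ_\phi(\tN,W)-a\tN(\phi U')-anQ_\phi(\tW,\tW)+\cO(1),\\
S_{\hD_\phi}&=2aQ_\phi(\tN,m)-a\tN(\phi U')+\tfrac anQ_\phi(\tN,\tN)+\cO(1).
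\end{align*}
Both are $\cO(1)$ by \eqref{sizes}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
After multiplying by a cutoff we may assume that all coefficients are in $C_c^\infty(J)$. Let $\tilde F=\hD_{\chi_1}\cdots\hD_{\chi_l}F$, and call $G=\sE_{\phi_1}\cdots\sE_{\phi_k}\tilde F$ a \emph{word} of length $k$. By \eqref{comm} it suffices to bound $\EE G(h)$ for words. The same relations show that $G$ is homogeneous of degree $k$ in $h$, and that $\sF_\chi G$ is a sum of words of length $k-1$, in each of which a pair $\phi_i,\phi_j$ is replaced by $\chi\phi_i\phi_j$.

Let $h_0(x)=\sum w_j\ck(x-x_j)-U'(x)$. Then $h=\lambda^{-1}h_0+c_0$ on the circle, and $h=\lambda^{-1}h_0+(\lambda^{-1}-1)x$ on the line. Both $\lambda^{-1}$ and $c_0$ are $\cO(1)$. The Taylor expansion of $G$ in the last term is finite. It writes $G(h)$ as a sum of words evaluated at $h_0$, with coefficients that are $\cO(1)$. So it suffices to prove the stated bound for $\EE[\zeta\,G(h_0)]$ whenever $\zeta=\cO(1)$, with a constant depending linearly on finitely many of the constants in \eqref{O}. We use induction on the length.

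For length $0$, integrate by parts $l$ times. Each step replaces $\zeta$ by $-Z\zeta-S_Z\zeta=\cO(1)$. Then apply the Cauchy--Schwarz inequality.

For the inductive step we compare $X_\phi$ with $\sE_\phi$. By \eqref{poles}, the function
\[
x\mapsto X_{C_\omega}h_0(x)-\tfrac12C_\omega(x)\big(h_0(x)^2-h_0(\omega)^2\big)
\]
has no poles. On the circle it has opposite finite limits at $\pm i\infty$, so it vanishes. On the line its behavior at infinity shows that it equals $-x-\omega$. Integrating against $\mu_\phi$ gives $X_\phi h_0=\frac12\phi h_0^2-\frac12\int C_\omega h_0(\omega)^2d\mu_\phi$ in both cases. Hence, for a word $G$,
\[
(\sE_\phi G)(h_0)=X_\phi[G(h_0)]+\frac12\int h_0(\omega)^2\,(\sF_{C_\omega}G)(h_0)\,d\mu_\phi(\omega).
\]
Multiply by $\zeta$ and take expectations. By \eqref{Ik}, $G(h_0)$ is smooth in $(x,w)$, so the first term gives $-\EE[(X_\phi\zeta+S_{X_\phi}\zeta)G(h_0)]$. The induction hypothesis applies to this. In the second term $\zeta h_0(\omega)^2=\cO(1)$ by Lemma \ref{lem:O}, so the hypothesis applies for each $\omega$, with an extra factor $\delta^{-1}(\delta/|\Im\omega|)^{M'}$. By \eqref{HS} this factor integrates to at most $C|\phi|_{M'+1}$.
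\end{proof}

\section{Circular ensembles}\label{s:C}

\subsection{The finite size correction}

For a test function $F$ put
\[
b_n=\EE[(D^2+D)F](\Lambda_n)=\frac{d^2}{dt^2}\EE F(\Lambda_n/t)\Big|_{t=1},
\]
and define $b$ in the same way from $\Lambda$.

\begin{lemma}\label{lem:stepC}
Let $1\le L\le n$, and let $F$ be a test function on $(-L,L)$ with $|F|\le1$. Then $\EE F(\Lambda_{n+1})-\EE F(\Lambda_n)$ is $O(L^2/n^3)$, and it equals
\[
\frac1{12}\Big(\frac{b_n}{n^2(an-1)}+\frac{b_{n+1}}{N^2(aN+1)}\Big)+O(L^4/n^5).
\]
Both statements remain true with $(D/L)^jF$ in place of $F$, and $\EE[(D/L)^jF](\Lambda_n)=O(1)$.
\end{lemma}

\begin{proof}
Take $\delta=L/n$. In the angle variable $D/L=\hD_{x/\delta}$, and $|x/\delta|_M\le2$. So Proposition \ref{prop:key} absorbs extra factors $D/L$, and it is enough to treat a real $F$.

Let $T_s(x)=nx+\tau_s(x)$ and $F_s=F\circ T_s$. Then $\la F\ra_s=\EE F_s(\Xi_s)$ runs from $\EE F(\Lambda_n)$ to $\EE F(\Lambda_{n+1})$. Write a dot for $\partial_s$. The motion of $h$ is given by $-\cX_{\dot\tau}$, and $\dot F_s=\hD_{\psi}F_s$ with $\psi=n\dot\tau/(n+P)$. In terms of $\sigma=\tan(x/2)$,
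\[
\dot\tau=\frac{2\sigma}{1+s^2\sigma^2},\quad P=\frac{s(1+\sigma^2)}{1+s^2\sigma^2},\quad
1-e^{-i\tau}=\frac{2is\sigma}{1+is\sigma},\quad 2r\kappa=(1-s)\frac{1-i\sigma}{1-is\sigma}.
\]
Proposition \ref{prop:idC} with $\phi=\psi/n$ therefore gives
\[
\frac d{ds}\la F\ra_s=\frac{s(1-s)}{an}H(s),\qquad H(s)=\Re\,\EE[\cX_\chi\cX_{\tilde\chi}F_s],\qquad
\chi=\frac{2\sigma}{1+is\sigma},\quad\tilde\chi=\frac{1-i\sigma}{1-is\sigma}\,\psi .
\]
Each of $\chi,\tilde\chi,\dot\tau,\psi$ is $\sigma$ times a smooth function of $(\sigma,s\sigma,s/n)$. So its $j$th derivative in $s$ has norm $|\cdot|_M$ at most $C\delta^{j+1}$. Differentiating $H$ either differentiates one of these functions, or inserts $-\cX_{\dot\tau}$ on the left, or inserts $\hD_\psi$ next to $F_s$. Proposition \ref{prop:key} gives $H=O(\delta^2)$, which proves the first claim, and $H''=O(\delta^4)$. Hence
\[
\la F\ra_1-\la F\ra_0=\frac{H(0)+H(1)}{12an}+O(\delta^4/n).
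\]
Here $H(0)=\EE\,\cX_{2\sigma}^2F_0$ and $H(1)=\frac nN\EE\,\cX_{\sin x}^2F_1$. Replacing $2\sigma$ and $\sin x$ by $x$ costs $O(\delta^4)$, by Proposition \ref{prop:key} and continuity at $s=0$.

At both ends $(v,c_0)$ is independent of the points, $\EE[c_0v_j]=0$, and $\EE[v_jv_k]=\nu_s(1+\mathbf 1_{j=k}/a)$. The Dirichlet moments and $\EE Y_0^2=\EE\frac{1+|\alpha|^2}{1-|\alpha|^2}=\frac{an+1}{an-1}$ give
\[
\nu_0=\frac a{n(an-1)},\qquad \nu_1=\frac a{N(aN+1)}.
\]
By \eqref{poles}, for $s=0,1$,
\[
\EE[\cX_x^2F_s\,|\,x]=\nu_s(D^2+D)F_s+\frac{\nu_s}a\sum_j\Delta^{-2a}\partial_{x_j}\big(\Delta^{2a}x_j^2\,\partial_{x_j}F_s\big).
\]
The last sum has mean zero, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp} and Corollary \ref{cor:FS}]
First let $F$ be a test function. Lemma \ref{lem:stepC} and the convergence of $\Lambda_n$ give $b=O(L^2)$ and $b_n=b+O(L^4/n^2)$. Also
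\[
\frac1{n^2(an-1)}+\frac1{N^2(aN+1)}=\frac1a\Big(\frac1{n^2}-\frac1{N^2}\Big)+O(n^{-5}).
\]
Summing over all sizes from $n$ on, we get $\EE F(\Lambda)-\EE F(\Lambda_n)=b/(12an^2)+O(L^4/n^4)$. If $n\le CL$ this is trivial, since $b=O(L^2)$.

Apply the same argument to $D^jF(\cdot/t)$, with $t$ in a compact subset of $(0,\infty)$ and $n\ge CL$. It shows that all derivatives of $\EE F(\Lambda_n/t)$ and $\EE F(\Lambda/t)$ are bounded independently of $F$. It also shows that the $j$th derivative of
\[
\EE F(\Lambda_n/t)-\EE F(\Lambda/t)+\frac{t^2}{6\beta n^2}\frac{d^2}{dt^2}\EE F(\Lambda/t)
\]
is $O(L^{j+4}/n^4)$. By the Arzel\`a--Ascoli theorem these bounds survive pointwise limits of functions bounded by $1$. They therefore hold for all measurable $F$, which proves the theorem.

Taking $F=(1-\xi)^{\#(0,2\pi)}$ gives $\mathcal E_n=\mathcal E-s^2\partial_s^2\mathcal E/(6\beta n^2)+O(n^{-4})$, and this may be differentiated twice in $s$. This proves the corollary for $\xi\ne0$. The two-point function is $\frac12\partial_s^2\EE[\#(\#-1)]$, where $\#$ counts the points in $(0,2\pi s)$. Proposition \ref{prop:key} involves only $\|F\|_2$, and for fixed $L$ all moments of $\cN(\varrho(\cdot/L))$ are bounded along the rescaled paths by \eqref{sizes}. So for fixed $L$ the argument applies to $\cN(\varrho(\cdot/L))^2$ times any bounded $F$. This covers $\#(\#-1)$.
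\end{proof}

\subsection{The sharp constant}

Let $K(L)$ be the supremum of $\frac{d^2}{dt^2}\EE F(\Lambda/t)|_{t=1}$ over measurable $0\le F\le1$ depending on $(-L,L)$. By the limiting argument above, test functions give the same supremum. Theorem \ref{thm:exp} shows that
\begin{equation}\label{dK}
d_L(\Lambda_n,\Lambda)=\frac{K(L)}{12an^2}+O(L^4/n^4).
\end{equation}

\begin{lemma}\label{lem:K}
We have $K(1)>0$, and $K(L)/L^2\to a/(2\sqrt{2\pi e})$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Suppose that $K(1)=0$. Using both $F$ and $1-F$, we see that the probability of at least two points in $(0,\ell)$ is affine in $\ell\in(0,1]$. It is $o(\ell)$ as $\ell\to0$, because $\Lambda$ is simple and stationary with finite intensity. So it vanishes, contradicting \citet{HV}.

For the limit take $n=\lceil L^2\rceil$, $\delta=L/n$ and $s=1$. Let $\phi_0\in C_c^\infty(\R)$ equal $x$ on $[-1,1]$, and let $\phi=\phi_0(\cdot/\delta)$. We enlarge $J$ by a constant factor so that it contains the support of $\phi$. By Lemma \ref{lem:stepC}, $b/L^2=\EE\hD_\phi^2F_1+o(1)$ uniformly in $F$. Below, $\mathcal Z$ is a standard normal variable.

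By \eqref{loop} and \eqref{sizes}, for functions $G$ of the points $\EE\hD_\phi G=-\EE[SG]$, where $S=2a\cN(\phi^*)+\cO(1/L)$ and $\phi^*(x)=Q_\phi(\delta_x,m)$. The map $\phi\mapsto\phi^*$ is the Fourier multiplier $\frac i2\operatorname{sgn}k$, so $|\phi^*|_M\le C$. Therefore
\[
\hD_\phi S=2a\,m\big(\phi\,(\phi^*)'\big)+\cO(1/L)\ \to\ -a[\phi_0]^2\qquad\text{in }L^2 .
\]
As $\frac d{du}\EE e^{iuS}=u\,\EE[e^{iuS}\hD_\phi S]$, the variable $S$ is asymptotically centered normal with variance $a[\phi_0]^2$. It is bounded in $L^4$. From $\EE\hD_\phi^2F_1=\EE[F_1(S^2+\hD_\phi S)]$ we get
\[
\limsup K(L)/L^2\le a[\phi_0]^2\,\EE(\mathcal Z^2-1)_+ .
\]

Conversely, let $g\in C_c^\infty(-1,1)$, $Y=\tN(g(\cdot/\delta))$ and $F_1=\mathcal F(Y)$, with $0\le\mathcal F\le1$ and $\mathcal F'\in C_c^\infty$. By \eqref{sizes}, $\hD_\phi Y\to-\frac1{2\pi}\int g$ and $\hD_\phi^2Y\to0$ in $L^4$. So $\EE\hD_\phi^2F_1\to(\frac1{2\pi}\int g)^2\,\EE\mathcal F''(\varsigma\mathcal Z)$ with $\varsigma^2=[g]^2/a$, by Lambert's theorem. We have $\varsigma^2\EE\mathcal F''(\varsigma\mathcal Z)=\EE[\mathcal F(\varsigma\mathcal Z)(\mathcal Z^2-1)]$. Optimizing over $\mathcal F$,
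\[
\liminf K(L)/L^2\ge\frac a{[g]^2}\Big(\frac1{2\pi}\int g\Big)^2\,\EE(\mathcal Z^2-1)_+ .
\]

The function $g_*=\sqrt{(1-x^2)_+}$ has Hilbert transform $\phi_*=x-\operatorname{sgn}(x)\sqrt{(x^2-1)_+}$. Thus $[\phi_*]^2=[g_*]^2=\frac1{2\pi}\int g_*\phi_*'=\frac1{2\pi}\int g_*=\frac14$. A slight dilation, an even mollifier and a distant cutoff approximate $g_*$ and $\phi_*$ in $H^{1/2}$ by admissible $g$ and $\phi_0$. So both bounds tend to $\frac a4\EE(\mathcal Z^2-1)_+=a/(2\sqrt{2\pi e})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
The function $K$ is nondecreasing, so Lemma \ref{lem:K} gives $K(L)\asymp L^2$ for $L\ge1$. Now \eqref{dK} gives the upper bound and \eqref{const}. It also gives the lower bound when $L/n$ is below a small constant. Since $d_L$ is nondecreasing in $L$, this extends to $L\le n$ for all but finitely many $n$. For these $d_1>0$, because $\Lambda_n$ has at most $n$ points in $(-1,1)$.

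For \eqref{coupling}, couple $\Lambda_k$ and $\Lambda_{k+1}$ by revealing the windows $(-2^j,2^j)$ for $j=0,1,\dots$ in turn. As long as the processes agree, use a maximal coupling of the two conditional laws of the next window. Afterwards continue independently. The first disagreement occurs at stage $j$ with probability at most $2d_{2^j}(\Lambda_k,\Lambda_{k+1})$. By Lemma \ref{lem:stepC}, the processes differ in $(-L,L)$ with probability $O(L^2/k^3)$ when $k\ge CL$.

Glue these couplings into a Markov chain in $k$, and sum over $k\ge n$. The chain is a.s.\ eventually constant on each bounded window, and its limit satisfies \eqref{coupling}. The limit has the law of $\Lambda$. Finally, sample the driving Brownian motion from its conditional law given the spectrum.
\end{proof}

\section{Gaussian ensembles}\label{s:G}

Fix $|E|\le E_0$. In this section
\[
\alpha=\frac{\Phi(E)}{2\pi},\qquad j_n=\lfloor\alpha n\rfloor,\qquad
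Y=\cN(\varrho(\cdot/L))-\frac L{2\pi}\int\varrho ,
\]
and $F$ is a test function on $(-L,L)$ with $|F|\le1+Y^2$. We take $\delta$ to be a large constant times $L/n$, and we assume $n\ge C_0L$ with $C_0$ large.

\subsection{One step}

Let $\iota=0$ stand for the half path $t\to+\infty$, and $\iota=1$ for $t\to-\infty$. Put
\[
A^\iota=\frac{4-E^2}a\int_0^{\pm\infty}\frac{t\,dt}{R_t(E)^3}>0 .
\]
With $E=2\sin\varphi$ we have $\alpha=\frac12+\frac1\pi(\varphi+\sin\varphi\cos\varphi)$. The integral equals
\[
\frac14+\frac{\sin\varphi}{\cos^5\varphi}\Big(\pm\frac{3\pi}{16}+\frac38(\varphi+\sin\varphi\cos\varphi)+\frac14\sin\varphi\cos^3\varphi\Big).
\]
This gives the identity behind the exponent in Theorem \ref{thm:G}:
\begin{equation}\label{Aav}
(1-\alpha)A^0+\alpha A^1=1/a .
\end{equation}

A \emph{remainder} is a linear combination, with bounded coefficients, of operators $\partial^{j+1}$ and $\partial^jD$ with bounded $j\ge0$.

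\begin{lemma}\label{lem:stepG}
For $\iota=0,1$ there are a bounded real number $B^\iota_n$ and a remainder $\mathcal R^\iota_n$, not depending on $F$, such that
\[
\EE F(\Gamma_{n+1}-2\pi(j_n+\iota))=\EE\Big[\Big(1+\frac{A^\iota\partial^2+B_n^\iota\partial}n+\frac{\mathcal R_n^\iota}{n^2}\Big)F\Big](\Gamma_n-2\pi j_n)+O(\delta^2/n).
\]
The same holds for $\partial^j(D/L)^lF$ and its translates by bounded amounts, and all of these have bounded expectation.
\end{lemma}

\begin{proof}
For $x$ near $E$ let $\tau_t(x)=\int_t^{\pm\infty}\Phi'(x)R_{t'}(x)^{-1}dt'$. Then $\tau_0+2\pi\iota=\pi+2\arcsin(x/2)=\Phi-x\Phi'/2$. So
\[
N\Phi(x\sqrt{n/N})=n\Phi+\tau_0+2\pi\iota+e_n/n,
\]
where $e_n$ is bounded with all its derivatives. Set
\[
T_t=n\Phi+\tau_t+\frac{e_n}{n(1+t^2)}-2\pi j_n,\qquad F_t=F\circ T_t,\qquad \la F\ra_t=\EE F_t(\Xi_t).
\]
Then $\la F\ra_0$ is the left side of the claim, and $\la F\ra_{\pm\infty}=\EE F(\Gamma_n-2\pi j_n)$. By \eqref{sizes}, $\|F_t\|_2\le C$, also for bounded translates of $F$. In the variable $x$, the operators $\partial$ and $D/L$ have the form $\hD_\chi$ with $|\chi|_M\le C$. So Proposition \ref{prop:key} absorbs them, and it is enough to treat $F$. We have
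\[
\partial_t\la F\ra_t=\EE\big[\cY_1F_t+\hD_{n\dot T/T'}F_t\big],\qquad n\dot T/T'=-1/R+O(n^{-1}\la t\ra^{-2}).
\]
By Proposition \ref{prop:idG} the leading terms cancel, and what is left carries a factor $1/n$.

We now remove the fields $\cY$. Differentiate Proposition \ref{prop:idG} $k$ times in $t$, keeping $\phi$ and the test function $G$ fixed. This writes $\EE\,\cY_1^k\cY_\phi G$ as a combination of two kinds of terms. The first are $\EE\,\cY_1^j\hD_{\phi_j}G$ with $j\le k$ and $\phi_j=\phi\,\partial_t^{k-j}(1/R)$, which have fewer fields $\cY$. The second are $n^{-1}\EE\,\cY_1^j\cY_{\tilde\phi}G$, where $\tilde\phi$ is $\phi$ times a $t$-derivative of $1/R$ or $t/R$. Repeat this until each term either has no field $\cY$ or carries $n^{-3}$. Every term also has a factor $O(\la t\ra^{-2})$, from some $\phi_j$ or from its innermost $\cY$, see \eqref{Y}. Proposition \ref{prop:key} gives
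\[
\partial_t\la F\ra_t=\frac1n\EE\Big[\Big(-\frac ta\hD_{1/R}\hD_{1/R^2}+\hD_{\psi_t}+\frac{\mathcal L_t}n\Big)F_t\Big]+O(n^{-3}\la t\ra^{-2}).
\]
Here $\la t\ra^2\mathcal L_t$ is a bounded sum of nonempty products of fields $\hD_\phi$. These $\phi$, and $\la t\ra^2\psi_t$, are bounded with all their $x$-derivatives.

In the variable $y=T_t(x)$, such a field $\hD_\phi$ becomes $D_g$ with $g=(\phi T_t'/n)\circ T_t^{-1}$. Taylor's formula gives
\[
D_g=\phi(E)\Phi'(E)\,\partial+n^{-1}(c_1\partial+c_2D)+D_{\tilde g},
\]
where $c_1,c_2$ are bounded. In Proposition \ref{prop:key} the middle term has norm $O(\delta)$ and the last has norm $O(\delta^2)$. Using $D\partial=\partial D-\partial$ we obtain
\begin{equation}\label{flow}
\partial_t\la F\ra_t=\frac1n\Big\la\Big(-\frac{(4-E^2)\,t}{aR_t(E)^3}\,\partial^2+B_t\partial+\frac{\mathcal R_t}n\Big)F\Big\ra_t+O\Big(\frac{\delta^2}{n\la t\ra^{2}}\Big),
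\end{equation}
where $\la t\ra^2B_t$ is bounded and $\la t\ra^2\mathcal R_t$ is a remainder.

Applied to $G=\partial^j(D/L)^lF$, this shows first that $\la G\ra_t=\la G\ra_{\pm\infty}+O(1/n)$. Inserting that in \eqref{flow} gives $\la\partial^jF\ra_t=\la\partial^jF+n^{-1}\partial^j(c_3\partial^2+c_4\partial)F\ra_{\pm\infty}+O(\delta/n)$, with bounded $c_3,c_4$. Insert both facts in \eqref{flow} and integrate over $t$. The new errors are $O(\delta/n^2)=O(\delta^2/n)$.
\end{proof}

\subsection{A heat equation for the position of the window}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:G}]
For $b$ in a fixed bounded interval let
\[
\gamma_n(b)=\EE F(\Gamma_n-2\pi j_n+b),
\]
and define $\tilde\gamma_n$ in the same way from $DF/L$. These functions have bounded derivatives of all orders. All error terms below hold with any fixed number of derivatives in $b$. Let $\iota_n=j_{n+1}-j_n\in\{0,1\}$. Lemma \ref{lem:stepG} for $F(\cdot+b)$ reads
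\begin{equation}\label{rec}
\gamma_{n+1}\big(b+2\pi(\iota_n-\iota)\big)=\gamma_n(b)+\frac{A^\iota\gamma_n''(b)+B_n^\iota\gamma_n'(b)}n+\frac L{n^2}\rho_n^\iota(b)+O(\delta^2/n).
\end{equation}
Here $\rho^\iota_n$ is a bounded multiple of $\tilde\gamma_n$, plus a combination of derivatives of positive order of $\gamma_n$ and $\tilde\gamma_n$ with bounded coefficients that are affine in $b$.

Comparing $\iota=0$ with $\iota=1$ shows that $\gamma_n(b+2\pi)-\gamma_n(b)=O(1/n)$. Take $\chi\in C_c^\infty(-2\pi,2\pi)$ with $\sum_l\chi(\cdot+2\pi l)=1$, and define the periodic function $p_n=\sum_l(\chi\gamma_n)(\cdot+2\pi l)$. Then $p_n=\gamma_n+O(1/n)$. Periodize \eqref{rec} with $\iota=\iota_n$, and write $A_n=A^{\iota_n}$, $B_n=B_n^{\iota_n}$. We get
\begin{equation}\label{heat}
p_{n+1}=\exp\Big(\frac{A_n\partial_b^2+B_n\partial_b}n\Big)p_n+O(\delta/n).
\end{equation}
The partial sums of $\iota_k-\alpha$ are bounded. So \eqref{Aav} gives $\sum_{l=k}^{n-1}A_l/l=a^{-1}\log(n/k)+O(1)$. On functions of mean zero, the exponential in \eqref{heat} contracts every $L^2$ Sobolev norm by $e^{-A_n/n}$. Starting at a size of order $L$, we obtain for $j\ge1$
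\begin{equation}\label{osc}
\sup|p_n^{(j)}|\le C(L/n)^{1/a}+C\sum_{L\le k\le n}\frac L{k^2}\Big(\frac kn\Big)^{1/a}.
\end{equation}
For $a\ne1$ this is $O(\delta^{\min(1,1/a)})$.

For $a=1$ the sum has a logarithm, which we remove by a second pass. For every $a$, the bound \eqref{osc} and its version for $DF/L$ show that all derivatives of positive order of $\gamma_n$ and $\tilde\gamma_n$ are $O(\delta^\theta)$, where $\theta=\min(\frac12,\frac1a)$. So $\rho_n^\iota$ is a bounded constant plus $O(\delta^\theta)$, and \eqref{rec} now gives $p_n=\gamma_n+O(\delta^\theta/n)$. Periodizing and passing to the exponential now cost $O(\delta^\theta/n^2)$. Thus
\begin{equation}\label{heat2}
\text{the error in \eqref{heat} is a constant plus }O(\delta^{1+\theta}/n).
\end{equation}
We may therefore replace $L/k^2$ in \eqref{osc} by $L^{1+\theta}/k^{2+\theta}$. This gives $p_n'=O(\delta)$ for $a=1$.

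By \eqref{heat}, the mean of $p_n$ over a period is within $O(\delta)$ of its limit. This limit is $\EE F(\Lambda)$, because $\EE F(\Lambda_n^E)=\gamma_n(2\pi(j_n-\alpha n))$ and $\Lambda_n^E\Rightarrow\Lambda$. We conclude that
\begin{equation}\label{upper}
|\EE F(\Lambda_n^E)-\EE F(\Lambda)|\le C(L/n)^{\min(1,1/a)}\qquad\text{whenever }|F|\le1+Y^2 .
\end{equation}
This proves the upper bound for $n\ge CL$. For smaller $n$ it is trivial.
\end{proof}

\subsection{Lower bounds}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:G}]
Since $d_L$ is nondecreasing in $L$, after enlarging $L_0$ it suffices to treat $L/n$ below a small constant.

\emph{The case $\beta\ge2$.} Take $E=0$. Let $\Theta$ be smooth, equal to $1$ on $(-\infty,-\frac12]$ and to $0$ on $[\frac12,\infty)$. For a configuration $\{y_j\}$ set
\[
F=\prod_je^{2\pi i\Theta(y_j/L)} .
\]
This has modulus $1$ and depends only on the points in $(-L,L)$. On configurations with at most $N$ points it is a polynomial in the sums $\cN(g^k)$, where $g=e^{2\pi i\Theta(\cdot/L)}-1$. So at each size it agrees with a test function, and \eqref{heat2} applies.

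Fix a small $\eps>0$, put $n_1=\lceil L/\eps\rceil$, and let $L\to\infty$. Then $\gamma_{n_1}(b)=\EE e^{2\pi i\cN(g_b)}$ for the $n_1$-particle gas, with $g_b=\Theta((n_1\Phi-2\pi j_{n_1}+b)/L)$. We have $n_1m(g_b)=n_1m(g_0)-b/2\pi$. The functions $g_b$ converge with all derivatives to $g_*=\Theta((\Phi-\pi)/\eps)$, and $\tN(g_b-g_*)\to0$ by Lemma \ref{lem:local} and \eqref{HS}.

The function $g_*(2\cos\vartheta)$ has smooth unit steps of width of order $\eps$ at $\vartheta=\pm\pi/2$. Its coefficients satisfy $c_k=-\frac2{\pi k}(\sin\frac{k\pi}2+O(k\eps))$ and $c_k=O(k^{-2}\eps^{-1})$. So its variance in \eqref{clt} is $(\beta\pi^2)^{-1}\log(1/\eps)+O(1)$. Let $\hat p_n$ be the coefficient of $e^{-ib}$ in $p_n$. It follows that $|\hat p_{n_1}|\ge c\,\eps^{1/a}$ for $L\ge L_0(\eps)$, with $c$ independent of $\eps$.

By \eqref{heat2}, $|\hat p_{k+1}|\ge e^{-A_k/k}|\hat p_k|-CL^{1+\theta}/k^{2+\theta}$. Since $1/a\le1<1+\theta$, iteration gives
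\[
|\hat p_n|\ge(n_1/n)^{1/a}\big(c\,\eps^{1/a}-C\eps^{1+\theta}\big),\qquad n\ge n_1 .
\]
Fix $\eps$ so small that the right side is at least $c'(L/n)^{1/a}$. If $L_0$ is large, this dominates $p_n-\gamma_n=O(1/n)$. So $\gamma_n$ oscillates by at least a constant times $(L/n)^{1/a}$ over a period, and some value $\gamma_n(b)$ is that far from $\EE F(\Lambda)$. This value is $\EE F(\Lambda_n^{E'})$ for some $E'=O(1/n)$.

\emph{The case $\beta<2$.} Fix a nonzero $\psi\ge0$ in $C_c^\infty(-E_0,E_0)$, and let $\eps=L/n$. For the $n$-particle gas,
\[
\int\psi(E)\,\EE Y(\Lambda_n^E)\,d\Phi(E)=\eps\,\EE\,\tN(\psi_\eps),\qquad
\psi_\eps(x)=\frac1\eps\int\psi(E)\,\varrho\Big(\frac{\Phi(x)-\Phi(E)}\eps\Big)d\Phi(E).
\]
As $\eps\to0$ we have $n\to\infty$, and $\psi_\eps\to\psi\int\varrho$ with all derivatives. By Lemma \ref{lem:local}, \eqref{HS} and \eqref{clt}, $\EE\,\tN(\psi_\eps)$ has a nonzero limit. So for small $\eps$ there is $|E|\le E_0$ with $|\EE Y(\Lambda_n^E)|\ge c\eps$, while $\EE Y(\Lambda)=0$.

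Let $Y_K$ be a smooth truncation of $Y$ with $|Y_K|\le2K$ and $|Y-Y_K|\le Y^2/K$. By \eqref{upper}, the expectations of $Y-Y_K$ for $\Lambda_n^E$ and $\Lambda$ differ by at most $C\eps/K$. For a large fixed $K$, those of $Y_K$ therefore differ by at least $c\eps/2$. Hence $d_L(\Lambda_n^E,\Lambda)\ge c\eps/(8K)$.
\end{proof}

\end{document}
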